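\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{quest}[thm]{Question}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal M}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\id}{\mathrm{id}}

\title{Invariant measures of minimal rectangle exchanges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the invariant probability measures of a minimal exchange of finitely many rectangles. For a minimal interval exchange these measures form a simplex whose dimension is bounded in terms of the number of intervals. We show that in the plane there is no restriction at all: every metrizable Choquet simplex arises from a minimal exchange of thirteen rectangles. Lebesgue measure may be placed at any given point of the simplex, and the exchange may be taken to be a skew product over any given irrational rotation. The proof describes the invariant measures as an inverse limit of sets of measure-valued weights, whose transition maps can be prescribed. As an application, every metrizable Choquet simplex arises from a minimal component of a billiard flow in a rational polyhedron.
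\end{abstract}

\section{Introduction}

Little is known about the invariant measures of piecewise isometries in dimensions greater than one. Goetz asked for a description of the non-atomic invariant measures of piecewise rotations (\cite{goetz}, see also \cite{zhang_lin}), and for non-invertible piecewise isometries even the existence of an invariant measure is a delicate matter (\cite{blank}). In dimension one the picture is classical. Katok and Veech proved that a minimal exchange of $d$ intervals has at most $d/2$ ergodic measures (\cite{katok,veech78}), and Buzzi--Hubert extended the finiteness to interval translation maps without periodic points (\cite{buzzi_hubert}). Thus the invariant probability measures form a finite-dimensional simplex. Our goal is to determine which simplices occur in dimension two.

A \emph{rectangle exchange} is a bijection $T$ of $[0,1)^2$ such that the square is a finite disjoint union of rectangles $[a,b)\times[c,d)$, on each of which $T$ is a translation (\cite{haller}). It is \emph{minimal} if every forward orbit is dense. We write $\M(T)$ for the convex set of $T$-invariant Borel probability measures, with the weak${}^*$ topology of measures on $[0,1]^2$. It always contains Lebesgue measure.

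Two sources of infinite-dimensional examples are known to us. A circle-valued step function over a rotation can be a measurable coboundary (\cite{veech69,guenais_parreau}), and then the associated skew product has a circle of ergodic measures. For such skew products the ergodic measures always form a single orbit of the fiber rotations (\cite{furstenberg}). Secondly, Chaika--Eskin showed that the self-joinings of a typical exchange $f$ of three intervals form the \emph{Poulsen simplex}, in which the extreme points are dense (\cite{chaika_eskin}). These are the invariant measures of the rectangle exchange $f\times f$, which is not minimal, since it preserves the diagonal.

Recall that a metrizable compact convex set is a \emph{Choquet simplex} if each of its points is the barycenter of a unique probability measure on the extreme points. The invariant probability measures of a homeomorphism of a compact metric space always form such a simplex. Our main result is that all of them arise from minimal exchanges of a bounded number of rectangles.

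\begin{thma}\label{mainthm:realization}
Let $K$ be a non-empty compact metrizable Choquet simplex, let $\kappa\in K$, and let $\theta\in(0,1)$ be irrational. Then there is a minimal exchange $T$ of thirteen rectangles, acting on the first coordinate as the rotation by $\theta$, and an affine homeomorphism $\M(T)\to K$ which sends Lebesgue measure to $\kappa$. Every measure in $\M(T)$ vanishes on each horizontal and each vertical line.
\end{thma}

\noindent For instance, a minimal exchange of thirteen rectangles can have any finite number of ergodic measures. More generally, by \cite{haydon}, its space of ergodic measures can be any non-empty Polish space. Lebesgue measure can be ergodic while the ergodic measures are dense in $\M(T)$.

The model for such results is Downarowicz's realization of all metrizable Choquet simplices by Toeplitz subshifts (\cite{downarowicz}). Cortez--Rivera-Letelier realized them on post-critical sets of logistic maps (\cite{cortez_rl}), and Bestvina--Rasmussen by geodesic laminations on surfaces of infinite type (\cite{bestvina_rasmussen}). In Theorem \ref{mainthm:realization} the simplex is that of the whole system, which has finitely many pieces. In fact, once $\theta$ is fixed, all our examples lie in one explicit family with three real parameters.

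We describe the family for a general fiber. Let $Y$ be a compact, metrizable, totally disconnected space, and let $r,\tau$ be homeomorphisms of $Y$ with $\tau^2=\id$. Set
\[s_1=\id,\qquad s_2=r,\qquad s_3=\tau.\]
The parameters are a number $h\in(0,\theta)$ and a positive vector $w=(w_1,w_2,w_3)$ with sum $1$. Cut $[0,1)=\R/\Z$ into consecutive half-open intervals of lengths $w_1,w_2,w_3$, and let $s(x)=s_j$ for $x$ in the $j$-th interval. Define a map of $[0,1)\times Y$ by
\begin{equation}\label{eq:T}
T(x,y)=\bigl(x+\theta,\ s(x+\theta)^{-1}s(x+h)\,y\bigr).
\end{equation}
Homeomorphisms of $Y$ act by push-forward on the space $\Prob(Y)$ of probability measures, and so does the average $E=\frac12(\id+\tau)$.

\begin{thma}\label{mainthm:operators}
Let $\theta\in(0,1)$ be irrational and let $P_1,P_2,\ldots$ be any sequence in $\{r,r^{-1},\tau,E\}$. Then there are parameters, with $h+w_2+w_3$ as small as we like, for which $\M(T)$ is affinely homeomorphic to the limit of the inverse system
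\[\Prob(Y)\xleftarrow{P_1}\Prob(Y)\xleftarrow{P_2}\Prob(Y)\xleftarrow{P_3}\ldots.\]
If $r$ is minimal, then so is $T$.
\end{thma}

\noindent No arithmetic condition on $\theta$ is needed. When $Y$ has two points, this recovers Chaika's theorem that a $\Z/2$-extension of a badly approximable rotation can be minimal without being uniquely ergodic (\cite{chaika}). To deduce Theorem \ref{mainthm:realization}, we take for $r$ an irrational rotation and for $\tau$ the swap of two adjacent arcs. We show that words in $r^{\pm1},\tau,E$ then approximate conditional expectations, and that these suffice to build any simplex.

A rectangle exchange can be carried out by mirrors, and this gives an application to billiards. A polyhedron, not necessarily convex, is \emph{rational} if the linear parts of the reflections in its faces generate a finite group. Each billiard orbit then moves in finitely many directions. In a rational polygon, each minimal component of a directional flow has finitely many ergodic measures, by the theorem of Katok and Veech.

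\begin{thma}\label{mainthm:billiards}
Every non-empty compact metrizable Choquet simplex is affinely homeomorphic to the set of invariant probability measures on a minimal component of a directional billiard flow in a rational polyhedron in $\R^3$. The number of faces is bounded independently of the simplex.
\end{thma}

Several of our techniques come from earlier work. Bestvina--Rasmussen describe transverse measures as an inverse limit of cones of weights, and realize a simplex by perturbing the maps of a Lazar--Lindenstrauss system until they have a geometric form (\cite[Sections 4 and 7]{bestvina_rasmussen}). We use both steps. In their setting the number of weights is allowed to grow without bound, while here there are always five weights, each of which is a measure on $Y$. Our renormalization by twists in horizontal and vertical cylinders is related to the constructions of Penner (\cite{penner}) and Hooper (\cite{hooper}).

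We have not tried to minimize the number of rectangles, and our examples all have a rotation as a factor. This leaves the following:

\begin{quest}
What is the least number of rectangles needed to realize every metrizable Choquet simplex? Can the exchange be chosen so that all of its ergodic measures are weakly mixing?
\end{quest}

\paragraph{Structure of the paper.}
In Section \ref{sec:inverselim} we describe $\M(T)$ as an inverse limit of sets of weights and prove minimality. In Section \ref{sec:operators} we show how to prescribe the transition maps and prove Theorem \ref{mainthm:operators}. In Section \ref{sec:averaging} we choose the fiber and approximate conditional expectations. We prove Theorem \ref{mainthm:realization} in Section \ref{sec:realization} and Theorem \ref{mainthm:billiards} in Section \ref{sec:billiards}.

\section{$\M(T)$ as an inverse limit}
\label{sec:inverselim}

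In this section and the next, $Y,r,\tau$ are arbitrary as above and $T$ is given by \eqref{eq:T}. We write $g\nu$ for the push-forward of a measure $\nu$ by a homeomorphism $g$, and $\|\cdot\|$ for the total variation norm. A \emph{box} is the product of an interval with a clopen subset of $Y$.

Since $\theta$ is irrational, each measure in $\M(T)$ projects to Lebesgue measure on $[0,1)$. Such a measure vanishes on the boundary of every box in $[0,1]\times Y$. Moreover, the pre-image of a box under $T$ is a finite union of boxes. This has the following consequence. If probability measures $\mu_n$ have projections converging to Lebesgue measure, and $\|T\mu_n-\mu_n\|\to0$, then every weak${}^*$ limit point of $(\mu_n)$ lies in $\M(T)$. In particular $\M(T)$ is compact, and its topology is that of convergence on boxes.

\subsection{Labelings and weights}

Run the subtractive Euclidean algorithm starting from $(H_0,W_0)=(\theta,1)$. If $H_n>W_n$, we call $n$ a \emph{row time} and set $(H_{n+1},W_{n+1})=(H_n-W_n,W_n)$. Otherwise we call $n$ a \emph{column time} and set $(H_{n+1},W_{n+1})=(H_n,W_n-H_n)$. There are infinitely many times of each kind, and $H_n,W_n\to0$.

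A \emph{labeling} assigns a row $i\in\{0,1\}$ to each row time and a column $j\in\{1,2,3\}$ to each column time, in such a way that each of the five labels occurs infinitely often. Rows are read modulo $2$ and columns modulo $3$. A labeling determines positive numbers
\[h_i^n=\sum_{\substack{m\geq n\\ m\text{ has row }i}}W_m,\qquad\qquad w_j^n=\sum_{\substack{m\geq n\\ m\text{ has column }j}}H_m.\]
They satisfy $h_0^n+h_1^n=H_n$ and $w_1^n+w_2^n+w_3^n=W_n$. We take $h=h_0^0$ and $w_j=w_j^0$ as the parameters of $T$.

Set $g_{0j}=\id$ and $g_{1j}=s_j$. Let $Z_n$ be the compact convex set of tuples $z=(\xi_0,\xi_1,\eta_1,\eta_2,\eta_3)$ of non-negative Borel measures on $Y$ with $\sum_i\|\xi_i\|=H_n$ and $\sum_j\|\eta_j\|=W_n$. We call these five measures \emph{weights}. The \emph{transition map} $M_n:Z_{n+1}\to Z_n$ changes exactly one weight:
\begin{equation}\label{eq:transition}
\xi_i\mapsto \xi_i+\sum_{j}g_{ij}\eta_j\quad\text{if $n$ has row $i$},\qquad
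\eta_j\mapsto \eta_j+\sum_{i}g_{ij}^{-1}\xi_i\quad\text{if $n$ has column $j$}.
\end{equation}

\begin{thm}\label{thm:inverselim}
There is an affine homeomorphism $\mu\mapsto(\xi_i^n,\eta_j^n)_{n\geq0}$ from $\M(T)$ to $\varprojlim(Z_n,M_n)$. The projection of $\mu$ to $Y$ is $\eta_1^0+\eta_2^0+\eta_3^0$. If $\lambda\in\Prob(Y)$ is invariant under $r$ and $\tau$, then the weights of $\mathrm{Leb}\times\lambda$ are $\xi_i^n=h_i^n\lambda$ and $\eta_j^n=w_j^n\lambda$.
\end{thm}

Informally, we consider the flow of slope one on a torus ruled into two rows of heights $h_i^n$ and three columns of widths $w_j^n$. An orbit carries a point of $Y$ along with it. When it passes from row $0$ to row $1$ in column $j$ this point is moved by $s_j$, and when it passes back it is moved by $s_j^{-1}$. Thus the holonomy around each row and each column is trivial. We may therefore remove a full twist from a row or a column, and obtain a system of exactly the same form. The weights record the flux along the rows and columns.

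\subsection{Removing a twist}

Let $X_n$ be the disjoint union of the six intervals $\{(i,j)\}\times[-h_i^n,w_j^n)$. These are nested as $n$ increases. Define a bijection of $X_n\times Y$ by
\[F_n(i,j,u,y)=\begin{cases}
(i+1,\ j,\ u+h_i^n,\ g_{i+1,j}\,g_{ij}^{-1}y)&\text{if }u<w_j^n-h_i^n,\\
(i,\ j+1,\ u-w_j^n,\ y)&\text{if }u\geq w_j^n-h_i^n.
\end{cases}\]
We say that a point \emph{moves up} in the first case and \emph{moves right} in the second. The interval indexed by $(i,j)$ is partitioned into its two \emph{entrances}, the \emph{left side} $[-h_i^n,0)$ and the \emph{bottom side} $[0,w_j^n)$. It is also partitioned into its two \emph{exits}, the \emph{top side} $[-h_i^n,w_j^n-h_i^n)$ and the \emph{right side} $[w_j^n-h_i^n,w_j^n)$. We often omit the factor $Y$ when speaking of images of intervals. Then $F_n$ translates each exit onto an entrance.

Let $C\subset X_0$ be the union of the three bottom sides in row $0$. We identify $C$ with $[0,1)$ using the coordinate $x=w_1+\cdots+w_{j-1}+u$. A move right preserves $x$ modulo $1$, and a move up from row $i$ adds $h_i^0$ to it. Hence $T$ is the first return map of $F_0$ to $C\times Y$. Every point reaches $C\times Y$ in bounded time. So we may identify $\M(T)$ with the set of $F_0$-invariant measures which give $C\times Y$ mass $1$. All of these project to the length measure on $X_0$.

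\begin{lem}\label{lem:twist}
The map $F_{n+1}$ is the first return map of $F_n$ to $X_{n+1}\times Y$. More precisely, the two maps agree on every exit of $X_{n+1}$, with the following exceptions.
\begin{enumerate}
\item If $n$ has row $i$, each top side of $X_{n+1}$ in row $i$ moves right three times and then moves up. The set $X_n\setminus X_{n+1}$ consists of one interval in each left side of row $i$. Each of these intervals is tiled by three intermediate images, one from each of the three top sides.
\item If $n$ has column $j$, each right side of $X_{n+1}$ in column $j$ moves up twice and then moves right. The set $X_n\setminus X_{n+1}$ consists of one interval in each bottom side of column $j$. Each of these intervals is tiled by two intermediate images, one from each of the two right sides.
\end{enumerate}
\end{lem}

\begin{proof}
The agreement on the remaining exits is immediate from the formula. In this proof we drop the superscript from lengths which are the same at times $n$ and $n+1$.

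In case (1), write $h'=h_i^{n+1}$, so that $h_i^n=h'+W_n$. Let $u\in[-h',w_k-h')$ lie in column $k$. For $t=1,2,3$ the number $u-(w_k+\cdots+w_{k+t-1})$ lies in $[-h'-W_n,-h')$. So the point moves right three times, staying outside $X_{n+1}$, and arrives at $u-W_n$ in column $k$. Since $u-W_n<w_k-h_i^n$, it then moves up to $u+h'$. This agrees with $F_{n+1}$, also on the fiber. In a fixed column $j$, the images obtained for $t=1,2,3$ are adjacent intervals of lengths $w_{j-1},w_{j-2},w_{j-3}$, read from right to left, and they tile $[-h'-W_n,-h')$.

In case (2), write $w'=w_j^{n+1}$, so that $w_j^n=w'+H_n$. A point $u\in[w'-h_k,w')$ in row $k$ moves up to $u+h_k\in[w',w'+h_k)$ in row $k+1$. It then moves up to $u+H_n\in[w'+h_{k+1},w'+H_n)$ in row $k$, and then right to $u-w'$. The two fiber maps cancel, so this agrees with $F_{n+1}$. In row $i$ the two intermediate images are $[w',w'+h_{i+1})$ and $[w'+h_{i+1},w'+H_n)$, which tile $[w',w'+H_n)$.
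\end{proof}

By induction, each exit of $X_n$ is carried by $F_0$ through a chain of intervals, which ends with an entrance of $X_n$ and does not meet $X_n$ before that. At each step $F_0$ acts as a translation times a single homeomorphism of $Y$. We call the intervals of these twelve chains, omitting the initial exits, the \emph{tiles of level $n$}. They partition $X_0$, they have length at most $\max(H_n,W_n)$, and the tiles of level $n+1$ refine those of level $n$.

\begin{proof}[Proof of Theorem \ref{thm:inverselim}]
Let $\mu\in\M(T)$, viewed as an $F_0$-invariant measure. Restrict $\mu$ to the left side of $X_n$ indexed by $(i,j)$ and project to $Y$; call the result $\xi_{ij}^n$. Do the same for the bottom side, and call the result $g_{ij}\eta_{ij}^n$. Push each intermediate image in Lemma \ref{lem:twist} forward to the entrance at which it returns. This gives
\begin{equation}\label{eq:increments}
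\begin{aligned}
\xi_{ij}^n&=\xi_{ij}^{n+1}+\sum_k g_{ik}\,\eta^{n+1}_{i+1,k}&&\text{for all $j$, if $n$ has row $i$},\\
\eta_{ij}^n&=\eta_{ij}^{n+1}+\sum_k g_{kj}^{-1}\,\xi^{n+1}_{k,j+1}&&\text{for all $i$, if $n$ has column $j$},
\end{aligned}
\end{equation}
while the other measures are the same at times $n$ and $n+1$. The increments of $\xi_{ij}^n$ do not depend on $j$, and $\|\xi_{ij}^n\|=h_i^n\to0$. Hence $\xi^n_{ij}=\xi_i^n$ does not depend on $j$. In the same way $\eta_{ij}^n=\eta_j^n$ does not depend on $i$. Now \eqref{eq:increments} becomes \eqref{eq:transition}, so we have defined a map $\M(T)\to\varprojlim Z_n$. It is affine and continuous, and the last two assertions of the theorem are clear from the definition.

If $t$ is a tile and $D\subset Y$ is clopen, then $\mu(t\times D)$ is determined by the weights, since we may push $t\times D$ forward to the end of its chain. The lengths of the tiles tend to $0$, so the weights determine $\mu$ on all boxes. Thus our map is injective.

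For surjectivity, take $(\xi_i^n,\eta_j^n)_n\in\varprojlim Z_n$. The masses $\|\xi_i^n\|$ and $\|\eta_j^n\|$ tend to $0$ and have the same increments as $h_i^n$ and $w_j^n$, so they are equal to these numbers. Define a measure $\mu_n$ on $X_0\times Y$ as follows. Over the left and bottom sides of $X_n$ indexed by $(i,j)$, it is the product of normalized length with $\xi_i^n$ and $g_{ij}\eta_j^n$, respectively. Over the other tiles of level $n$, it is obtained by pulling back along the chains. Then $\mu_n$ projects to length. The measures $F_0\mu_n$ and $\mu_n$ differ only over the first tile of each chain, so $\|F_0\mu_n-\mu_n\|\leq2\mu_n(X_n\times Y)\to0$. As at the start of this section, any limit point $\mu$ is $F_0$-invariant.

The computation leading to \eqref{eq:increments} uses only invariance along the chains of level $n+1$, so it applies to $\mu_{n+1}$. Together with \eqref{eq:transition}, it shows that $\mu_{n+1}(t\times D)=\mu_n(t\times D)$ when $t$ is an entrance of $X_n$. Pulling back, the same holds for every tile $t$ of level $n$. Hence $\mu(t\times D)=\mu_n(t\times D)$, and $\mu$ has the given weights. Finally, a continuous bijection between compact Hausdorff spaces is a homeomorphism.
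\end{proof}

\subsection{Minimality}

\begin{prop}\label{prop:minimal}
If $r$ is minimal then, for any labeling, every forward orbit of $T$ is dense.
\end{prop}

\begin{proof}
We first show that each $\mu\in\M(T)$ has full support. Its weights decrease with $n$, and each label occurs infinitely often. So \eqref{eq:transition} shows that for fixed $n$ and all large $m$,
\[\xi_1^n\geq r\eta_2^m,\qquad \eta_2^n\geq\xi_0^m,\qquad \xi_0^n\geq\eta_1^m,\qquad \eta_1^n\geq\xi_1^m.\]
Combining these inequalities, for fixed $n$ and $k\geq0$ we have $\xi_1^n\geq r^k\xi_1^m$ for all large $m$. If $D$ is non-empty and clopen, then finitely many sets $r^{-k}D$ cover $Y$. One of them has positive measure for $\xi_1^m$, so $\xi_1^n(D)>0$. Every other weight dominates a translate of some $\xi_1^m$, so all weights have full support. Any box with non-empty interior contains a box over a tile, and therefore has positive measure.

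Now take any forward orbit. The projections of its empirical measures converge to Lebesgue measure, so these measures have a limit point in $\M(T)$. This limit has full support, so the orbit is dense.
\end{proof}

\section{Prescribing the transition maps}
\label{sec:operators}

In this section we prove Theorem \ref{mainthm:operators}. If we use only one row and one column for a long time, the five weights collapse to a single probability measure, up to a small error. When we switch to another row and column, this measure is moved by an operator which we can compute.

We give $Z_n$ the metric
\[d_n(z,z')=\max\Bigl\{\frac1{H_n}\sum_i\|\xi_i-\xi_i'\|,\ \frac1{W_n}\sum_j\|\eta_j-\eta_j'\|\Bigr\}.\]
By \eqref{eq:transition}, each $M_n$ is $1$-Lipschitz. For $n\leq m$ we write $M_{nm}=M_n\circ\cdots\circ M_{m-1}$, and we use the same notation for other inverse systems. Let $\iota_n^{ij}:\Prob(Y)\to Z_n$ be the isometric embedding which sends $\nu$ to the tuple with $\xi_i=H_ng_{ij}\nu$, $\eta_j=W_n\nu$, and the other three weights zero.

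\subsection{Runs}

A \emph{run of type $(i,j)$} is an interval of times $[n,m)$ in which all row times have row $i$ and all column times have column $j$. Its \emph{ratio} is $\delta=\max\{H_m/H_n,W_m/W_n\}$, which tends to $0$ as $m\to\infty$ for fixed $n$. The Euclidean algorithm gives non-negative integers $a,b,c,d$ with $ad-bc=1$ and
\[H_n=aH_m+bW_m,\qquad W_n=cH_m+dW_m.\]
Set $p=aH_m/H_n$, so that $1-p=bW_m/H_n$. For a tuple of weights $z$, set
\[A(z)=\sum_{i'}g_{i'j}^{-1}\xi_{i'},\qquad B(z)=\sum_{j'}g_{ij}^{-1}g_{ij'}\eta_{j'}.\]
Define an affine, continuous, $1$-Lipschitz map $\pi:Z_m\to\Prob(Y)$ by
\[\pi(z)=p\,\frac{A(z)}{H_m}+(1-p)\,\frac{B(z)}{W_m}.\]

\begin{lem}\label{lem:run}
For all $z\in Z_m$ we have $d_n\bigl(M_{nm}z,\ \iota_n^{ij}\pi(z)\bigr)\leq4\delta$. Moreover, for any type $(i',j')$,
\begin{equation}\label{eq:switch}
\pi\circ\iota_m^{i'j'}=p\,g_{i'j}^{-1}g_{i'j'}+(1-p)\,g_{ij}^{-1}g_{ij'}.
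\end{equation}
\end{lem}

\begin{proof}
Formula \eqref{eq:switch} follows by substitution. The transition map at a time with row $i$ replaces $(A,B)$ by $(A+B,B)$, and the one at a time with column $j$ replaces it by $(A,A+B)$. Hence $z'=M_{nm}z$ satisfies
\[A(z')=aA(z)+bB(z),\qquad B(z')=cA(z)+dB(z).\]
Thus $A(z')=H_n\pi(z)$. Also $B(z')/W_n$ is given by the formula for $\pi(z)$ with $p$ replaced by $p'=cH_m/W_n$. Since $ad-bc=1$, we have $p-p'=H_mW_m/(H_nW_n)\leq\delta^2$. So $\|B(z')/W_n-\pi(z)\|\leq2\delta^2$.

The weights other than $\xi_i$ and $\eta_j$ are unchanged during the run. So the remaining row weight of $z'$ has mass at most $H_m$, and the remaining column weights have total mass at most $W_m$. These masses also bound $\|\xi_i'-g_{ij}A(z')\|$ and $\|\eta_j'-B(z')\|$, respectively. The two terms defining the distance are therefore at most $2\delta$ and $2\delta+2\delta^2$.
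\end{proof}

To obtain a genuine average in \eqref{eq:switch}, we need to keep $p$ away from $0$ and $1$.

\begin{lem}\label{lem:balanced}
For each $n$ there are arbitrarily large $m$ for which $p\in[\frac15,\frac45]$.
\end{lem}

\begin{proof}
We have $p/(1-p)=(a/b)(H_m/W_m)$. When $m$ is increased by one, $(a,b)$ becomes $(a,a+b)$ if $m$ is a row time and $(a+b,b)$ if it is a column time. Consider a maximal string of $N$ consecutive row times, late enough that $a$ and $b$ are already positive before the preceding column time. At its start we have $b/a=y$ and $H_m/W_m=N+x$, with $x,y\in(0,1)$. After $k$ of its steps,
\[\frac p{1-p}=\frac{N-k+x}{k+y}.\]
If $N\geq2$ and $k=\lfloor N/2\rfloor$, this lies in $(\frac12,3)$. The same holds for $(1-p)/p$ along a string of at least two column times. The only remaining case is that row and column times eventually alternate. Then just after a late row time both $b/a$ and $W_m/H_m$ lie in $(1,2)$, so $p/(1-p)\in(\frac14,1)$.
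\end{proof}

\subsection{Approximating inverse systems}

The next lemma is a form of Brown's approximation theorem (\cite{brown}) and of Elliott's approximate intertwining argument (\cite{elliott}). We include the short proof.

\begin{lem}\label{lem:intertwining}
For $k\geq1$, let $K_k$ and $L_k$ be weak${}^*$ compact convex sets of tuples of measures on $Y$. Give each a metric defined by a norm equivalent to the total variation norm. Let
\[f_k:K_{k+1}\to K_k,\qquad f_k':L_{k+1}\to L_k,\qquad \iota_k:L_k\to K_k,\qquad \pi_k:K_{k+1}\to L_k\]
be affine, weak${}^*$ continuous and $1$-Lipschitz. Suppose that $f_k$ is uniformly within $\epsilon_k$ of $\iota_k\pi_k$, that $f'_k$ is uniformly within $\epsilon_k$ of $\pi_k\iota_{k+1}$, and that $\sum\epsilon_k<\infty$. Then the limits
\[\Phi(z)_k=\lim_{m\to\infty}f'_{km}\pi_m(z_{m+1}),\qquad \Psi(\nu)_k=\lim_{m\to\infty}f_{km}\iota_m(\nu_m)\]
exist in norm and define mutually inverse affine homeomorphisms between $\varprojlim K_k$ and $\varprojlim L_k$.
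\end{lem}

\begin{proof}
For $z\in\varprojlim K_k$, compare $\pi_m(z_{m+1})$ and $f'_m\pi_{m+1}(z_{m+2})$ with $\pi_m\iota_{m+1}\pi_{m+1}(z_{m+2})$. This shows that they are within $\epsilon_{m+1}+\epsilon_m$ of each other. Similarly, for $\nu\in\varprojlim L_k$, the points $\iota_m(\nu_m)$ and $f_m\iota_{m+1}(\nu_{m+1})$ are within $2\epsilon_m$ of each other. So both limits exist uniformly in norm, and they define continuous affine maps between the inverse limits. Moreover, the distances from $\Phi(z)_k$ to $\pi_k(z_{k+1})$ and from $\Psi(\nu)_k$ to $\iota_k(\nu_k)$ are at most $2\sum_{m\geq k}\epsilon_m$. It follows that the distance from $\Psi\Phi(z)_k$ to $z_k$ tends to $0$. This distance is non-decreasing in $k$, since the $f_k$ are $1$-Lipschitz. So it is always $0$. The same argument shows that $\Phi\Psi$ is the identity.
\end{proof}

\subsection{Completing the proof of Theorem \ref{mainthm:operators}}

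\begin{proof}[Proof of Theorem \ref{mainthm:operators}]
We may assume that $r$ and $\tau$ both occur infinitely often among the $P_k$, since inserting the word $rr^{-1}\tau\tau$ does not change the inverse limit.

We build the labeling from consecutive blocks $[n_k,n_{k+1})$, with $n_1=0$. Each block is a finite sequence of runs, the first of which has type $(1,1)$. By \eqref{eq:switch}, a switch from type $(i,j)$ to type $(i',j')$ contributes the identity if $j=j'$ or if $i=i'=0$. It contributes $s_j^{-1}s_{j'}$ if $i=i'=1$. The switch from $(1,1)$ to $(0,3)$ contributes $p\,\id+(1-p)\tau$. We use the following blocks, where the product of the contributions includes the switch to the first run of the next block.
\[\begin{array}{c|l|l}
P_k&\text{types of the runs}&\text{product of the contributions}\\\hline
s_j\ \ (j=2,3)&(1,1),\ (1,j),\ (0,j),\ (0,1)&s_j\\
r^{-1}&(1,1),\ (0,1),\ (0,2),\ (1,2)&r^{-1}\\
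E&(1,1),\ (0,3),\ (0,1),\ \text{repeated $N$ times}&\prod_{t=1}^N\bigl(p_t\,\id+(1-p_t)\tau\bigr)
\end{array}\]
In the last line we use Lemma \ref{lem:balanced} to arrange that each $p_t\in[\frac15,\frac45]$. Since $\tau^2=\id$, the product is $E+\prod_t(2p_t-1)\cdot\frac12(\id-\tau)$. It is within $(3/5)^N$ of $E$, and we choose $N$ with $(3/5)^N\leq2^{-k}$.

Choose the runs one after another, so long that the ratios of the runs in the $k$-th block add up to at most $2^{-k}/4$. Each run then contains times of both kinds. So all five labels occur infinitely often, and we have a labeling. If the very first run is $[0,m)$, then $h+w_2+w_3\leq H_m+W_m$, which we can make as small as we like.

Suppose that the $k$-th block has $l$ runs, with contributions $Q_1,\ldots,Q_l$. Let $\pi$ be the map associated with its last run, and set
\[f_k=M_{n_kn_{k+1}},\qquad \iota_k=\iota_{n_k}^{11},\qquad \pi_k=Q_1\cdots Q_{l-1}\pi.\]
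All the maps involved are $1$-Lipschitz. So applying Lemma \ref{lem:run} to each run shows that $f_k$ is within $2^{-k}$ of $\iota_k\pi_k$. Also $\pi_k\iota_{k+1}=Q_1\cdots Q_l$ is within $2^{-k}$ of $P_k$. By Theorem \ref{thm:inverselim} and Lemma \ref{lem:intertwining}, we obtain an affine homeomorphism
\[\Phi:\M(T)\to\varprojlim(\Prob(Y),P_k).\]
The statement about minimality is Proposition \ref{prop:minimal}.
\end{proof}

We record two properties of this homeomorphism.

\begin{lem}\label{lem:extra}
If $\lambda\in\Prob(Y)$ is invariant under $r$ and $\tau$, then $\Phi(\mathrm{Leb}\times\lambda)=(\lambda,\lambda,\ldots)$. If all coordinates of $\Phi(\mu)$ are non-atomic, then so is the projection of $\mu$ to $Y$.
\end{lem}

\begin{proof}
The weights of $\mathrm{Leb}\times\lambda$ are multiples of $\lambda$, so each $\pi_k$ sends them to $\lambda$. This proves the first claim. For the second, write $\Phi(\mu)=(\nu_k)$. By the formula for $\Psi$, each weight $\eta_j^0$ is a norm limit of finite linear combinations of translates of the $\nu_k$. So it is non-atomic, and hence so is $\sum_j\eta_j^0$.
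\end{proof}

\begin{ex}
Let $Y$ have two points, let $r=\tau$ swap them, and take $P_k=\tau$ for all $k$. The inverse limit is the segment $\Prob(Y)$. So every irrational rotation has a minimal $\Z/2$-extension, skewed over two intervals, with exactly two ergodic measures. Compare \cite{chaika}.
\end{ex}

\section{Averaging with two interval exchanges}
\label{sec:averaging}

From now on, fix an irrational $\alpha\in(0,\frac14)$ and let $\Lambda=\Z+\Z\alpha$. An \emph{arc} will mean a half-open arc of $\R/\Z$ with endpoints in $\Lambda$. Let $r$ be the rotation by $\alpha$. Let $\tau$ swap $J=[0,\alpha)$ with $rJ=[\alpha,2\alpha)$ by translations, and fix all other points.

Let $Y$ be the Cantor set obtained from the circle by doubling each point of $\Lambda/\Z$. Its clopen sets are the finite unions of arcs. Both $r$ and $\tau$ define homeomorphisms of $Y$ which preserve Lebesgue measure $\lambda$, and $r$ is minimal and uniquely ergodic. Let $G$ be the group generated by $r$ and $\tau$.

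The following lemma is a special case of the commutator argument used by Matui for topological full groups (\cite{matui}). A similar pair of interval exchanges appears in \cite[Theorem 8.1]{dfg}.

\begin{lem}\label{lem:threecycle}
If $U$ is an arc of length at most $\alpha$, then $G$ contains the map which permutes $U,rU,r^2U$ cyclically by translations and fixes all other points.
\end{lem}

\begin{proof}
After conjugating by a power of $r$, we may assume that $U=[t,\alpha)$ with $t\in\Lambda\cap[0,\alpha)$. A conjugate $\tau'$ of $\tau$ by a power of $r$ swaps $[\alpha+t,2\alpha+t)$ with $[2\alpha+t,3\alpha+t)$. Note that $3\alpha+t<1$. For $y\in U$, the maps $\tau$ and $\tau'$ act on $\{y,y+\alpha,y+2\alpha\}$ as the two adjacent transpositions. Outside these triples their supports are disjoint. So $(\tau\tau')^2$ is the required map or its inverse.
\end{proof}

A \emph{word} is a finite product of the operators $r,r^{-1},\tau,E$. Each word is a convex combination $V=\sum c_gg$ of elements of $G$. It acts on functions by $V^*f=\sum c_g\,f\circ g$, so that $(V\nu)(f)=\nu(V^*f)$. A \emph{partition} will be a finite partition of $Y$ into non-empty clopen sets. For a partition $\mathcal P$, let $\mathbb E_{\mathcal P}f$ be the function whose value on each $D\in\mathcal P$ is the $\lambda$-average of $f$ over $D$.

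\begin{prop}\label{prop:averaging}
Let $\mathcal P$ and $\mathcal Q$ be partitions and let $\epsilon>0$. Then there is a word $V$ such that
\[\|V^*f-\mathbb E_{\mathcal P}f\|_\infty\leq\epsilon\]
for every $\mathcal Q$-measurable function $f$ with $\|f\|_\infty\leq1$.
\end{prop}

\begin{proof}
Let $\mathcal R$ be a partition which refines $\mathcal P$ and $\mathcal Q$, and for which $J$ and $rJ$ are measurable. Take a short arc $U\subset J$, and decompose $Y$ into the towers of first return to $U$ under $r$. Subdivide the towers so that every floor is an arc contained in one element of $\mathcal R$.

If $U$ is short enough, all the towers are tall. By unique ergodicity, the proportion of the floors of a tower which lie in a given element of $\mathcal R$ is then as close as we like to the measure of that element. We may therefore assume that every tower has height at least $2|\mathcal P|$, meets each $D\in\mathcal P$, and has the following property: for $f$ as in the statement, the average of $f$ over its floors in $D$ is within $\epsilon/2$ of the $\lambda$-average of $f$ over $D$.

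By Lemma \ref{lem:threecycle}, $G$ contains the $3$-cycles of consecutive floors of each tower. So it contains the full alternating group on the floors of each tower, acting trivially on the other towers.

Consider a tower of height $q$. Its bottom floor lies in $J$, and its top floor lies in $r^{-1}J$, which is disjoint from $J$. So $\tau$ preserves the tower and acts on its floors as a product of $t\geq1$ disjoint transpositions, where $t$ is the number of floors in $J$. Visits to $J$ are at least four steps apart, so
\[t\leq q/4\leq(q-|\mathcal P|)/2.\]
Call a pair of floors \emph{allowed} if they lie in the same tower and in the same element of $\mathcal P$. By the last inequality, the tower contains $t$ disjoint allowed pairs, and we may include among them any given allowed pair in the tower. Choose such a collection in every tower, and let $\sigma$ be the involution which swaps all the chosen pairs. On each tower $\sigma$ has the same cycle type as $\tau$, and $\tau$ commutes with an odd permutation, namely any one of its transpositions. So $\sigma=g\tau g^{-1}$ for some $g\in G$. Hence $\frac12(\id+\sigma)=gEg^{-1}$ is a word.

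Choose finitely many such involutions $\sigma_1,\ldots,\sigma_l$, so that each allowed pair is swapped by one of them. Let $\mathcal V\subset L^2(\lambda)$ be the finite-dimensional space of functions which are constant on floors. The operators $\frac12(\id+\sigma_i)^*$ are orthogonal projections of $\mathcal V$. Their common fixed space $\mathcal V_0$ consists of the functions which are constant on the intersection of each tower with each element of $\mathcal P$. Their product $\Pi$ fixes $\mathcal V_0$ and preserves $\mathcal V_0^\perp$. It has norm less than $1$ on $\mathcal V_0^\perp$, since a vector whose norm is preserved by $\Pi$ is fixed by each of the projections. Thus $\Pi^N$ converges to the orthogonal projection onto $\mathcal V_0$. By our choice of towers, this projection sends $f$ to a function uniformly within $\epsilon/2$ of $\mathbb E_{\mathcal P}f$. So for $N$ large, a word $V$ with $V^*=\Pi^N$ has the required property.
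\end{proof}

\section{Realizing Choquet simplices}
\label{sec:realization}

In this section we prove Theorem \ref{mainthm:realization}. We use the following theorem of Lazar--Lindenstrauss:

\begin{thm}[{\cite[Corollary to Theorem 5.2]{lazar_lindenstrauss}}]\label{thm:ll}
Every non-empty compact metrizable Choquet simplex is affinely homeomorphic to the limit of an inverse sequence of finite-dimensional simplices and affine maps.
\end{thm}

So write $K=\varprojlim(\Delta_n,\varphi_n)$ and $\kappa=(\kappa_n)_{n\geq1}$. We view $\Delta_n$ as a simplex of probability vectors with the $\ell^1$ metric. Then $\varphi_n:\Delta_{n+1}\to\Delta_n$ is a matrix whose columns are probability vectors, and it is $1$-Lipschitz. Set $\epsilon_n=2^{-n}$. We first approximate the matrices $\varphi_n$ by the overlaps of a sequence of partitions.

\begin{lem}\label{lem:partitions}
There are partitions $\mathcal P_n=\{D_i^n\}_i$, indexed by the vertices of $\Delta_n$, with the following properties. The vector $m_n=(\lambda(D_i^n))_i$ is within $2\epsilon_n$ of $\kappa_n$. Each column of the matrix
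\[\psi_n(i,j)=\frac{\lambda(D_i^n\cap D_j^{n+1})}{\lambda(D_j^{n+1})}\]
is within $3\epsilon_n$ of the corresponding column of $\varphi_n$.
\end{lem}

\begin{proof}
We arrange inductively that $m_n>(1-\epsilon_n)\kappa_n$ in every coordinate. This implies the first property. Since $\Lambda$ is dense in $\R$, a clopen set can be cut into non-empty clopen pieces whose proportions approximate any given probability vector. In particular we can choose $\mathcal P_1$.

Given $\mathcal P_n$, recall that $\varphi_n\kappa_{n+1}=\kappa_n$. So we may choose a positive probability vector $q$, close to $\kappa_{n+1}$, such that
\[q>(1-\epsilon_{n+1})\kappa_{n+1}\qquad\text{and}\qquad e:=m_n-(1-\epsilon_n)\varphi_nq>0.\]
The coordinates of $e$ add up to $\epsilon_n$. Consider the positive numbers
\[c_{ij}=\bigl((1-\epsilon_n)\varphi_n(i,j)+e(i)\bigr)\,q(j).\]
They satisfy $\sum_jc_{ij}=m_n(i)$ and $\sum_ic_{ij}=q(j)$, and the vector $(c_{ij}/q(j))_i$ is within $2\epsilon_n$ of the $j$-th column of $\varphi_n$. Cut each $D_i^n$ into clopen pieces $D_{ij}$ of measure close to $c_{ij}$, and set $D_j^{n+1}=\bigcup_iD_{ij}$. If the approximation is good enough, both the bound on $\psi_n$ and the inductive hypothesis hold.
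\end{proof}

\begin{prop}\label{prop:words}
There are words $V_1,V_2,\ldots$ and an affine homeomorphism from $L=\varprojlim(\Prob(Y),V_n)$ to $K$ which sends $(\lambda,\lambda,\ldots)$ to $\kappa$. Every coordinate of every point of $L$ is non-atomic.
\end{prop}

\begin{proof}
Take the partitions $\mathcal P_n$ from Lemma \ref{lem:partitions}, and write $\mathbb E_n=\mathbb E_{\mathcal P_n}$. Enumerate the clopen subsets of $Y$ as $C_1,C_2,\ldots$. Given $V_1,\ldots,V_{n-1}$, choose a partition $\mathcal Q_n$ so fine that:
\begin{enumerate}
\item $\mathcal Q_n$ refines $\mathcal P_{n-1}$, if $n>1$;
\item the locally constant functions $V_{n-1}^*\cdots V_k^*\mathbf 1_{C_l}$ are $\mathcal Q_n$-measurable for all $k,l\leq n$;
\item $\lambda(Q)\leq\epsilon_n\lambda(D)$ for all $Q\in\mathcal Q_n$ and $D\in\mathcal P_n$.
\end{enumerate}
Let $V_n$ be the word given by Proposition \ref{prop:averaging} for $\mathcal P_n,\mathcal Q_n,\epsilon_n$. Whenever $\nu_n=V_n\nu_{n+1}$, we then have
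\begin{equation}\label{eq:forget}
|\nu_n(f)-\nu_{n+1}(\mathbb E_nf)|\leq\epsilon_n\qquad\text{for all $\mathcal Q_n$-measurable $f$ with $\|f\|_\infty\leq1$}.
\end{equation}

For $\nu=(\nu_n)\in L$, define $x_n=(\nu_{n+1}(D_i^n))_i\in\Delta_n$. Apply \eqref{eq:forget} at level $n+1$ to the functions $\sum_i\pm\mathbf 1_{D_i^n}$, as we may by (1). This gives $\|x_n-\psi_nx_{n+1}\|_1\leq\epsilon_{n+1}$, and hence
\begin{equation}\label{eq:chain}
\|x_n-\varphi_nx_{n+1}\|_1\leq4\epsilon_n.
\end{equation}
So the limits $\Theta(\nu)_n=\lim_m\varphi_{nm}x_m$ exist uniformly in $\nu$. They define a continuous affine map $\Theta:L\to K$ with $\|\Theta(\nu)_n-x_n\|_1\leq8\epsilon_n$. Note that if $y\in K$ and $\|x_n-y_n\|_1\to0$, then $\Theta(\nu)=y$. For the constant sequence $\lambda$ we have $x_n=m_n$, so its image is $\kappa$.

We check that $\Theta$ is injective. Suppose $\Theta(\nu)=\Theta(\nu')$, so that $\|x_n-x_n'\|_1\leq16\epsilon_n$. For $n\geq k,l$ we have $\nu_k(C_l)=\nu_n(f)$, where $f$ is the function in (2). The number $\nu_{n+1}(\mathbb E_nf)$ is a linear function of $x_n$ with coefficients in $[0,1]$. So \eqref{eq:forget} gives $|\nu_k(C_l)-\nu_k'(C_l)|\leq18\epsilon_n$. Letting $n\to\infty$ shows that $\nu=\nu'$.

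Next we check that $\Theta$ is surjective. Let $y\in K$. For each $m$, choose $\nu_{m+1}\in\Prob(Y)$ with $(\nu_{m+1}(D_i^m))_i=y_m$, and define $\nu_n=V_n\nu_{n+1}$ for $n\leq m$. Then \eqref{eq:chain} holds for $n<m$, so $\|x_n-y_n\|_1\leq8\epsilon_n$ for $n\leq m$. Passing to a diagonal subsequence as $m\to\infty$, we obtain a point of $L$ which satisfies this inequality for all $n$. Its image is $y$. Since $L$ is compact, $\Theta$ is a homeomorphism.

Finally, (3) and \eqref{eq:forget} give $\nu_n(Q)\leq2\epsilon_n$ for each $Q\in\mathcal Q_n$. A convex combination of bijections does not increase the mass of the largest atom of a measure. So for every $n\geq k$, each point has $\nu_k$-measure at most $2\epsilon_n$. Thus $\nu_k$ is non-atomic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm:realization}]
Let $P_1,P_2,\ldots$ be the letters of the infinite word $V_1V_2\cdots$ from Proposition \ref{prop:words}. The inverse limit of the $P_k$ is canonically $L$, and all coordinates of its points are non-atomic. Apply Theorem \ref{mainthm:operators} with $h+w_2+w_3<\min\{\theta,1-\theta\}$, and denote the resulting map of $[0,1)\times Y$ by $\widehat T$. All of its forward orbits are dense. By Lemma \ref{lem:extra}, there is an affine homeomorphism $\M(\widehat T)\to K$ which sends $\mathrm{Leb}\times\lambda$ to $\kappa$, and every measure in $\M(\widehat T)$ has a non-atomic projection to $Y$.

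Let $T$ be the map of $[0,1)^2$ given by the same formula \eqref{eq:T}, with $r$ and $\tau$ acting on $[0,1)$. By choosing the right-hand copy of each doubled point, we identify $[0,1)$ with a $G$-invariant subset of $Y$ whose complement is countable. Then $T$ is a restriction of $\widehat T$, so it is minimal. Every measure in $\M(\widehat T)$ is carried by this subset. Therefore the continuous projection $Y\to[0,1]$ induces a continuous affine bijection $\M(\widehat T)\to\M(T)$, which is a homeomorphism by compactness. Both marginals of each measure in $\M(T)$ are non-atomic, so these measures vanish on horizontal and vertical lines.

It remains to count the rectangles. Write $v=w_2+w_3$. The map $s(x+\theta)$ is the identity outside $[1-\theta-v,1-\theta)$, and $s(x+h)$ is the identity outside $[1-h-v,1-h)$. By our choice of parameters, these two intervals are disjoint and lie in $(0,1)$. So the square is divided into seven vertical strips, on which $T$ acts on the second coordinate by
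\[\id,\quad r^{-1},\quad\tau,\quad\id,\quad r,\quad\tau,\quad\id.\]
The only discontinuity of $x\mapsto x+\theta$ is at $1-\theta$, which is the edge of a strip. Thus $T$ is an exchange of $1+2+3+1+2+3+1=13$ rectangles.
\end{proof}

\section{Billiards in rational polyhedra}
\label{sec:billiards}

We call a billiard orbit \emph{regular} if it never meets an edge and never runs along a face. By a \emph{minimal component} we mean an invariant set of regular orbits, each of which is dense in the set, and which agrees up to volume zero with a finite union of sets of the form $(\text{polyhedron})\times\{\text{direction}\}$. The idea of carrying out piecewise translations by mirrors is familiar from the study of ray tracing (\cite{ray_tracing}).

A \emph{beam} is a family of parallel rays in a coordinate direction, whose cross section is a rectangle with sides parallel to the axes. A flat mirror placed across a beam at $45^\circ$ turns it into another beam, and all its rays travel the same distance between a cross section before the mirror and one after it. Two parallel mirrors form a \emph{periscope}. A periscope translates a vertical beam in the $x$ or $y$ direction, by any amount greater than its width. Four mirrors which turn a beam the same way in the $xz$-plane also act on its cross section by a translation.

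\begin{proof}[Proof of Theorem \ref{mainthm:billiards}]
Let $T$ be the rectangle exchange constructed above, with rectangles $R_1,\ldots,R_{13}$. Send a beam upwards through the cube $[0,1]^3$. Above the cube, separate the seven strips by periscopes in the $x$ direction. We take the strips from right to left, shifting each one higher up, and by a much smaller distance, than the one before. Thus the shifted beams do not meet. Separate the rectangles of each strip in the same way in the $y$ direction, choosing the distances so that the thirteen beams have disjoint $y$-ranges. Now fix a large number $L$. Shift the $k$-th beam in the $x$ direction, inside its own $y$-range, until its $x$-range starts at $kL$. Higher up, shift it in the $y$ direction, inside its own $x$-range, until its $y$-range starts at $kL$.

The rectangles $T(R_k)$ are also obtained by cutting seven vertical strips horizontally. So we may perform the same construction for them below the cube, with the rays traveling towards the cube and with the same $L$. The $k$-th upper beam is now directly above the $k$-th lower beam. Join them using four mirrors in the slab $kL\leq y\leq kL+1$, by a loop which passes around everything constructed earlier. By extending the loops in the $x$ direction, we make the total lengths of the thirteen circuits equal.

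Let $P$ be the solid swept out by all of these beams. It is a polyhedron with a bounded number of faces. Each face is normal to a vector $e_i$ or $e_i\pm e_j$, so the reflections generate a group of symmetries of the cube, and $P$ is rational. The mirrors are faces of $P$, and every other face is parallel to the beam it bounds. Hence the interior rays of the beams are billiard orbits. Their first return map to the top of the cube is $T$, and their return time is constant.

Discard the rays through the boundaries of the rectangles $R_k$, together with their orbits. This removes a set which is null for every measure in $\M(T)$, by the last assertion of Theorem \ref{mainthm:realization}. The remaining rays form a minimal component. The flow on it is the suspension, with constant roof, of the restriction of $T$ to an invariant set carrying all of $\M(T)$. So its invariant probability measures form a set affinely homeomorphic to $\M(T)$.
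\end{proof}

\end{document}
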